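\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vecm}{\boldsymbol{m}}
\newcommand{\vecp}{\boldsymbol{p}}
\newcommand{\vecr}{\boldsymbol{r}}
\newcommand{\vecv}{\boldsymbol{v}}
\newcommand{\vecx}{\boldsymbol{x}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Sparse rational points and finitary rigidity]{Sparse rational points on expanding horospheres and a finitary form of measure rigidity}
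\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
David and Shapira showed that, on a closed horosphere in the space of $d$-dimensional lattices, most rational points with large denominator $q$ have nearly equidistributed diagonal orbits. For prime $d\geq3$ we prove that the exceptions lie on $q^{1-\delta}$ hyperplanes modulo $q$. Equidistribution therefore persists, with a power-saving exceptional set, on every nondegenerate curve modulo a prime. We deduce this from a general theorem: if the diagonal orbit of a lattice is not equidistributed over a large region, then the product of the coordinates of one of its vectors lies in a fixed set of exponentially small Hausdorff content. The theorem assumes no invariant measure, and it also gives equidistribution for almost every point of any absolutely friendly fractal. In place of measure classification, the proof uses the Furstenberg set estimate of Ren and Wang and a closing lemma.
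\end{abstract}

\maketitle

\section{Introduction}

Put $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$, where $d\geq2$. We identify a point $\Gamma g$ of $X=\Gamma\backslash G$ with the lattice of row vectors $\Z^dg$. The invariant probability measure on $X$ is denoted by $\mu$, and the integral of a function $f$ by $\mu(f)$. For $t$ in $\fa=\{t\in\R^d:\sum_i t_i=0\}$ and $\vecx\in\R^{d-1}$ let
$$
a(t)=\diag(e^{t_1},\dots,e^{t_d}),\qquad n_+(\vecx)=\begin{pmatrix}1_{d-1}&0\\ \vecx&1\end{pmatrix}.
$$
The orbit $\Gamma n_+(\R^{d-1})$ is a closed horosphere, which $a(t)$ expands when $t_1,\dots,t_{d-1}>0$. Its rational points with denominator $q$ are indexed by
$$
\cR_q=\{\vecp/q:\ \vecp\in\Z^{d-1}\cap(0,q]^{d-1},\ \gcd(\vecp,q)=1\}.
$$
We parametrize the diagonal orbit of such a point $\vecr$ as $\Gamma n_+(\vecr)D(q,s)$, where
$$
D(q,s)=\diag(q^{s_1},\dots,q^{s_{d-1}},q^{s_d-1}),\qquad s_1+\dots+s_d=1 .
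$$
This lattice has a vector of length $q^{s_i}$ on the $i$th axis. The orbit thus escapes to the cusp once $s$ leaves the simplex
$$
\Delta=\{s\in\R^d:\ s_i>0,\ s_1+\dots+s_d=1\}.
$$
At the centre $s_0=(\frac1{d-1},\dots,\frac1{d-1},0)$ of a face of $\Delta$, the lattices lie on the closed orbit $\Gamma\backslash\Gamma H$ of $H=\SL_{d-1}(\R)\ltimes\R^{d-1}$. Write $\mu_0$ for the $H$-invariant probability measure on this orbit. The following is due to Einsiedler, Mozes, Shah and Shapira.

\begin{theorem}[\cite{EMSS}]
For $d\geq3$ and bounded continuous $f:\Gamma\backslash\Gamma H\to\R$,
$$
\lim_{q\to\infty}\frac1{\#\cR_q}\sum_{\vecr\in\cR_q}f(\Gamma n_+(\vecr)D(q,s_0))=\mu_0(f).
$$
\end{theorem}

Rates of convergence were obtained by Lee and Marklof \cite{LeeM} for $d=3$, and by El-Baz, Huang and Lee \cite{EHL} in all dimensions. David and Shapira studied the whole orbit. Given $f:X\to\R$, $\epsilon>0$ and an open set $\Delta'\subset\Delta$, call $\vecr\in\cR_q$ {\em irregular on $\Delta'$} if
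\begin{equation}\label{irr}
\bigg|\frac1{|\Delta'|}\int_{\Delta'}\big(f(\Gamma n_+(\vecr)D(q,s))-\mu(f)\big)\,ds\bigg|>\epsilon .
\end{equation}

\begin{theorem}[\cite{DS}]
Let $f$ be bounded continuous and $\epsilon>0$. Among the points $\vecp/q$ with all $p_i$ coprime to $q$, the proportion that are irregular on $\Delta$ tends to zero as $q\to\infty$.
\end{theorem}

These results concern sets of about $q^{d-1}$ points. Their proofs use Hecke operators or the uniqueness of the measure of maximal entropy, and do not reach much thinner sets. A natural test case is that of numerators on an algebraic curve modulo a prime $q$, where only about $q$ points remain. For $d=2$ algebraic conditions cut out sets of positive density, which were treated by Fouvry, Kowalski and Michel \cite{FKM}. For $d\geq3$, Weil's bound locates the points of a curve only on a scale far coarser than $1/q$, whereas the lattices in the middle of $\Delta$ depend on $\vecr$ at the scale $1/q$.

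Our first result describes where the irregular points can be.

\begin{theorem}\label{thm:rat}
Let $d\geq3$ be prime, $f:X\to\R$ bounded continuous and $\epsilon>0$. There are $\delta>0$ and $q_0$ with the following property. If $\Delta'\subset\Delta$ is a translate of $\theta\Delta$ and $q^\theta\geq q_0$, then there is a set of at most $q^{1-\delta\theta}$ vectors $\vecm\in\Z^d$, with $0<\max_i|m_i|<q$, such that every $\vecp/q\in\cR_q$ irregular on $\Delta'$ satisfies one of the congruences
\begin{equation}\label{cong}
m_1p_1+\dots+m_{d-1}p_{d-1}+m_d\equiv0\pmod q .
\end{equation}
\end{theorem}

In particular, $q^{1-\delta}$ hyperplanes contain all points irregular on $\Delta$. The exponent $1$ is the critical one, since $q$ parallel hyperplanes cover $\cR_q$. Any saving over it has the following consequence.

\begin{corollary}\label{cor:var}
Let $d,f,\epsilon$ be as above and $D\geq1$. There is $\delta>0$ such that the following holds for all large primes $q$. Let $V\subset\mathbb A^{d-1}$ be an absolutely irreducible variety over $\F_q$, of dimension $k\geq1$ and degree at most $D$, which lies in no hyperplane. Let $S\subset\cR_q$ be any set of at least $q^{k-\delta}$ points with numerators on $V$. Then at most $q^{-\delta}\#S$ points of $S$ are irregular on $\Delta$, and
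\begin{equation}\label{ens}
\frac1{|\Delta|}\int_\Delta\bigg|\frac1{\#S}\sum_{\vecr\in S}f(\Gamma n_+(\vecr)D(q,s))-\mu(f)\bigg|\,ds\leq2\epsilon .
\end{equation}
\end{corollary}

By the Lang--Weil estimate, $S$ may consist of all nonzero points of $V(\F_q)$. On a polynomial curve one may also restrict the parameter to primes, or to an interval of length $q^{1-o(1)}$. The lattices in \eqref{ens} govern the metric circulant graphs of Marklof and Str\"ombergsson \cite{MS}, and $s$ corresponds to the choice of edge lengths.

Theorem \ref{thm:rat} comes from a statement about arbitrary lattices, which is the main result of this paper. We use the maximum norm throughout, and write $\Nm(\vecv)=v_1\cdots v_d$. Fix a nonempty bounded open convex set $\Omega\subset\fa$, and let $\Omega_\delta$ be the set of its points at distance at least $\delta$ from the boundary. A {\em weight} is a measurable function $\sigma$ with values in $[-1,1]$. Put
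$$
E_T(x;f,\sigma)=\frac1{|\Omega|}\int_\Omega\sigma(t)\big(f(xa(Tt))-\mu(f)\big)\,dt .
$$

\begin{theorem}\label{thm:main}
Let $d\geq3$ be prime, $f:X\to\R$ bounded continuous, $\epsilon>0$ and $0<\kappa\leq1$. There are $\delta>0$ and $T_0$ with the following property. For every $T\geq T_0$ and every weight $\sigma$ on $\Omega$ there is a finite family $\cI$ of real intervals, each of length at least $e^{-T}$, with
$$
\sum_{I\in\cI}|I|^\kappa\leq e^{-\delta T},
$$
such that every $x\in X$ with $|E_T(x;f,\sigma)|>\epsilon$ admits $t\in\Omega_\delta$ and a vector $\vecv\in xa(Tt)$ satisfying
$$
0<\|\vecv\|\leq3,\qquad \Nm(\vecv)\in\bigcup_{I\in\cI}I .
$$
\end{theorem}

This is a finitary counterpart of the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} that, for prime $d\geq3$, the only ergodic probability measure of positive entropy for the diagonal group is $\mu$. To get equidistribution from their theorem, one must show that almost every ergodic component of a weak limit has positive entropy. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} do this for periodic orbits by counting lattice vectors, which bounds the mass of balls of each {\em fixed} radius; see \cite{OAI} for higher prime degrees. Our use of a single vector to detect concentration is taken from \cite{ELMV}. That route leads to qualitative statements for the full set $V(\F_q)$, but it cannot absorb a loss of even $\log q$ in the count. Theorem \ref{thm:main} absorbs a small power of $q$. For a quantitative use of \cite{EKL} in a different direction, see Usuki \cite{Usu}.

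The freedom to take $\kappa$ small gives a result for real points on the horosphere. A compactly supported probability measure $\lambda$ on $\R^{d-1}$ is {\em absolutely friendly} if there are $C,\kappa>0$ such that
\begin{equation}\label{friendly}
\lambda(2B)\leq C\lambda(B),\qquad \lambda\{\vecx\in B:\operatorname{dist}(\vecx,L)\leq\eta r\}\leq C\eta^\kappa\lambda(B)
\end{equation}
for all balls $B$ of radius $r\leq1$ centred in $\supp\lambda$, all affine hyperplanes $L$ and all $\eta>0$.

\begin{theorem}\label{thm:frac}
Let $d\geq3$ be prime, let $\lambda$ be absolutely friendly, and suppose that $t_1,\dots,t_{d-1}>0$ on $\Omega$. Then for $\lambda$-almost every $\vecx$ and all bounded continuous $f$,
$$
\lim_{T\to\infty}\frac1{|\Omega|}\int_\Omega f(\Gamma n_+(\vecx)a(Tt))\,dt=\mu(f).
$$
\end{theorem}

Earlier results on fractals, such as \cite{EFS,SW}, use invariance or self-similarity of $\lambda$. Here neither is assumed, and the dimension of $\lambda$ may be arbitrarily small. The statement is false for $d=2$, as the continued fractions with digits $1$ and $2$ show.

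Our results have three limitations. The exponent $\delta$ is not explicit. The estimate \eqref{ens} gives equidistribution for most $s\in\Delta$, and we do not obtain it at a prescribed $s$. Finally, $d$ is prime; for composite $d$ there are closed orbits of intermediate groups, which one lattice vector cannot detect.

The proof attaches to an arbitrary sequence of measures, at almost every time $t$, a local exponent $h_{ij}(t)\in[0,1]$ for each root, and shows that these are all $0$ or all $1$. The commutator argument of Einsiedler and Katok \cite{EK} becomes an incidence problem for points and lines in the plane, to which the theorem of Ren and Wang \cite{RW} applies. The low entropy method of \cite{EKL} is replaced by a closing lemma, related to the exclusion of exceptional returns in that paper. The use of sum-product and projection estimates in equidistribution, and their combination with closing lemmas, is familiar from random walks and unipotent flows \cite{BFLM,LM,BH}. The regularization by pigeonholing is of the kind used in \cite{OS,RW}.

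Section \ref{sec:horo} deduces Theorem \ref{thm:rat}, Corollary \ref{cor:var} and Theorem \ref{thm:frac} from Theorem \ref{thm:main}. The local exponents are constructed in Section \ref{sec:exp}. In Section \ref{sec:main} we reduce Theorem \ref{thm:main} to three propositions about them, which rest on the incidence estimate (Section \ref{sec:p1}), the closing lemma (Section \ref{sec:p2}) and a large deviation bound for $\mu$ (Section \ref{sec:p3}).

\section{Points on horospheres and dual lattices}\label{sec:horo}

Let $\ell(x)$ be the length of a shortest nonzero vector of $x$. Then $\ell(x)\leq1$ by Minkowski's theorem, and $t\mapsto\log\ell(xa(t))$ is $1$-Lipschitz. Passing to the dual lattice $x^*$ preserves $\mu$, and $(xa(t))^*=x^*a(-t)$. Hence Theorem \ref{thm:main}, applied to $x\mapsto f(x^*)$ and $-\Omega$, also holds with $\vecv\in(xa(Tt))^*$. In this section we use it in that form.

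\begin{proof}[Proof of Theorem \ref{thm:rat}]
We allow a weight $\sigma(s)$ in the integral \eqref{irr}. The vectors $\vecm$ will depend on $\sigma$, but $\delta$ and $q_0$ will not.

Let $\Omega=\{t\in\fa:t_i>-1\text{ for all }i\}$ and $T=\frac\theta d\log q$, and let $s'$ be the barycentre of $\Delta'$. Then $\Delta'=s'+\frac\theta d\Omega$ and $D(q,s'+\frac\theta dt)=D(q,s')a(Tt)$. The dual of $\Gamma n_+(\vecp/q)D(q,s)$ consists of the vectors $(m_1q^{-s_1},\dots,m_dq^{-s_d})$ with $\vecm\in\Z^d$ satisfying \eqref{cong}. Apply Theorem \ref{thm:main} with $\kappa=\frac1{2d}$. Each irregular point then satisfies \eqref{cong} for some $\vecm\neq0$ with
$$
|m_i|\leq3q^{s_i},\qquad m_1\cdots m_d\in qI,
$$
where $I\in\cI$, $s\in\Delta'$, and $q^{s_i}\geq e^{\delta T}$ for all $i$. In particular $|m_i|\leq3qe^{-\delta T}<q$.

Rounding to powers of $2$, we place these $\vecm$ in $O(T^d)$ boxes $|m_i|\leq B_i$ with $B_i\geq e^{\delta T}$ and $q\leq B_1\cdots B_d\ll q$. Fix one box, and suppose its longest side is $B_1$, so that $B_1\geq q^{1/d}\geq e^T$. There are $O(qe^{-\delta T})$ vectors in it with a zero coordinate. Now fix $I$. The number of vectors with $0<|m_i|\leq|I|^\kappa B_i$ for some $i$ is $O(|I|^\kappa q)$. For all remaining vectors $|m_2\cdots m_d|\geq|I|^{1/2}B_2\cdots B_d$. Given $m_2,\dots,m_d$, the number of possible $m_1$ is then $O(1+|I|^{1/2}B_1)=O(|I|^{1/2}B_1)$. The total number of $\vecm$ is therefore
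$$
\ll T^dq\Big(e^{-\delta T}+\sum_{I\in\cI}|I|^\kappa\Big)\ll T^dqe^{-\delta T}.
$$
This proves the theorem with $\delta/2d$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:var}]
By B\'ezout's theorem, each congruence \eqref{cong} has at most $Dq^{k-1}$ solutions in $V(\F_q)$. Let $3\delta$ be the exponent in Theorem \ref{thm:rat}. For any weight, at most $Dq^{k-3\delta}\leq q^{-\delta}\#S$ points of $S$ are then irregular on $\Delta$. The weight $1$ gives the first claim. For the second, let $\sigma(s)$ be the sign of the expression inside the absolute value in \eqref{ens}. The left side of \eqref{ens} becomes the mean over $S$ of the weighted averages, which is at most $\epsilon+O(q^{-\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
By \cite[Theorem 3.3]{KLW}, $\lambda$-almost every point is the centre of a ball $U$ for which there are $C,\alpha>0$ with
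\begin{equation}\label{klw}
\lambda\{\vecx\in U:\ell(\Gamma n_+(\vecx)a(t))<r\}\leq Cr^\alpha\qquad(r>0,\ t_1,\dots,t_{d-1}\geq0).
\end{equation}
Since $\ell(x)\ll\ell(x^*)^{1/(d-1)}$, the dual lattices satisfy a bound of the same form. We show that the set of $\vecx\in U$ with $|E_T(\Gamma n_+(\vecx);f,1)|>\epsilon$ has measure exponentially small in $T$. The theorem then follows from the Borel--Cantelli lemma, applied to integers $T$, rational $\epsilon$ and a countable dense set of $f\in C_c(X)$.

Apply Theorem \ref{thm:main} with the exponent $\kappa\leq1$ of \eqref{friendly}, and put $\eta=\delta/(2d+2)$. Discard those $\vecx$ whose dual lattice has a nonzero vector of length at most $3e^{-\eta T/d}$ at some time in $T\Omega$. They have exponentially small measure, by \eqref{klw} on a $1$-net of $T\Omega$. For any other $\vecx$, the vector supplied by the theorem has the form
$$
\vecv=\Big(m_1e^{-Tt_1},\dots,m_{d-1}e^{-Tt_{d-1}},\big(m_d-\textstyle\sum_{i<d}m_ix_i\big)e^{-Tt_d}\Big),\qquad\vecm\in\Z^d .
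$$
All its coordinates satisfy $|v_i|\geq e^{-\eta T}$, since otherwise a change of $t$ by less than $\eta$ would shorten it to length $3e^{-\eta T/d}$. At the cost of bounded factors in the $v_i$, we may restrict $t$ to $O(T^{d-1})$ values.

Fix one such $t$, and let $r=\exp(-T\max_i(t_i-t_d))$. Cover $\supp\lambda$ with bounded overlap by balls $B$ of radius $r$ centred in it. As a function of $\vecx$, the coordinate $v_d$ has gradient of size between $e^{-\eta T}/r$ and $1/r$, up to constants. Hence $\vecv$ stays bounded on all of $B$, and only $O(e^{\eta T})$ vectors $\vecm$ occur for the undiscarded points of $B$. For each of them, $\Nm(\vecv)$ is an affine function of $\vecx$ with gradient $\gg e^{-d\eta T}/r$. By \eqref{friendly}, it lies in $I$ on a subset of $B$ of measure $O(e^{d\eta T}|I|^\kappa\lambda(B))$. Summing over $I$, $\vecm$, $B$ and $t$ gives $O(T^{d-1}e^{-\delta T/2})$.
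\end{proof}

\section{Boxes and local exponents}\label{sec:exp}

A {\em shape} is a real $d\times d$ matrix $w$ with $w_{ii}=0$ and $w_{ik}\leq w_{ij}+w_{jk}$ for all $i,j,k$. It describes the polytope
$$
P(w)=\{t\in\fa:\ t_j-t_i\leq w_{ij}\text{ for all }i,j\}.
$$
The bound $w_{ij}$ is attained, namely at $(w_{i1},\dots,w_{id})$ minus its mean. Shapes form a convex cone. We order them entrywise, and note that the entrywise maximum $v\vee w$ of two shapes is a shape. A point $t\in\fa$ has the shape $[t]_{ij}=t_j-t_i$, and $\one$ denotes the shape with all off-diagonal entries equal to $1$. Let $\cW$ be the bounded set of shapes with $P(w)\subset\Omega$.

For a large parameter $T$ and small $r>0$ put
$$
B_w(r)=\{g\in G:\ |(g-1)_{ij}|\leq re^{-Tw_{ij}}\text{ for all }i,j\}.
$$
The inequalities defining a shape imply that $B_w(r)^{-1}$ and $B_w(r)B_w(r)$ lie in $B_w(3r)$. We have $a(-Tt)B_w(r)a(Tt)=B_{w-[t]}(r)$, which for $t\in P(w)$ is a coordinate box near the identity. Thus
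\begin{equation}\label{vol}
\operatorname{vol}B_w(r)\asymp r^{d^2-1}\exp\Big(-T\sum_{i,j}w_{ij}\Big).
\end{equation}
Packing translates of a small box of shape $w\vee w'$ shows that, for fixed $C$, the set $B_w(Cr)$ is covered by
\begin{equation}\label{cover}
O\Big(\exp\Big(T\sum_{i,j}(w'_{ij}-w_{ij})_+\Big)\Big)\quad\text{left translates of }B_{w'}(r).
\end{equation}

Now let $T=T_n\to\infty$, and let $\nu=\nu_n$ be finitely supported probability measures on $X$. We suppress the index $n$. The sequence is {\em tame} if
$$
\ell(xa(Tt))\geq e^{-o(T)}\quad\text{uniformly for }x\in\supp\nu,\ t\in\Omega .
$$
A {\em refinement} is obtained by passing to a subsequence, restricting $\nu$ to a set of mass $e^{-o(T)}$, and renormalizing.

The injectivity radius at $y\in X$ is $\gg\ell(y)^d$. For a tame sequence we can therefore choose $\rho=e^{-o(T)}$, tending to zero, such that for each fixed $C$ and all large $n$
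\begin{equation}\label{inj}
g\mapsto xg\ \text{ is injective on }B_{[t]}(C\rho)\qquad(x\in\supp\nu,\ t\in\Omega).
\end{equation}
A {\em $w$-box} is a set $yB_w(\rho)$ with $y\in X$. Let $N(w)$ be the least number of $w$-boxes that cover $\supp\nu$, and $M(w)$ the largest mass of a $w$-box. By \eqref{cover}, multiplying the radius $\rho$ by a constant changes these quantities only by bounded factors. We use this without further comment.

\begin{lemma}\label{lem:J}
Every tame sequence has a refinement for which there is a function $J$ on $\cW$ with
\begin{equation}\label{NM}
N(w)=e^{(J(w)+o(1))T},\qquad M(w)=e^{-(J(w)+o(1))T}
\end{equation}
uniformly in $w$. For any tame sequence satisfying \eqref{NM} the following hold, all shapes being in $\cW$.
\begin{enumerate}[\rm(a)]
\item $J([t])=0$, and $J(w')-J(w)\leq\sum_{i,j}(w'_{ij}-w_{ij})_+$.
\item Given $u$ and finitely many $v\geq u$, there is a $u$-box centred in $\supp\nu$, of mass at least $e^{-(J(u)+o(1))T}$, whose intersection with $\supp\nu$ is covered for each $v$ by $e^{(J(v)-J(u)+o(1))T}$ $v$-boxes.
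\item If $u\leq v$ and $u\leq w$, then $J(v\vee w)+J(u)\leq J(v)+J(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{vol} and \eqref{inj} we have $N([t])\ll\rho^{1-d^2}=e^{o(T)}$. Hence $N(w)\leq e^{O(T)}$ by \eqref{cover}.

Fix $w$ and put $m(x)=\nu(xB_w(\rho))$. A box of radius $\rho/9$ containing $x$ lies in $xB_w(\rho)$. So the set $\{m\leq m_0\}$ has mass $O(m_0)$ in every $w$-box, and
\begin{equation}\label{light}
\nu\{m\leq m_0\}\ll m_0N(w).
\end{equation}
It follows that one of the sets $\{m_0/2<m\leq m_0\}$ has mass $\gg1/T$. A maximal disjoint family of $w$-boxes centred in this set has at most $2/m_0$ members, so $O(1/m_0)$ boxes cover it. After restricting to it and renormalizing, $N(w)M(w)\ll T$. Each further restriction of this kind multiplies the product by at most $O(T)$.

Apply this to the first $k$ terms of a dense sequence in $\cW$, with $k\to\infty$ slowly. As $N(w)M(w)\geq1$ always, a diagonal subsequence satisfies \eqref{NM} on that dense sequence. By \eqref{cover}, both $T^{-1}\log N$ and $-T^{-1}\log M$ satisfy the inequality in (a) up to $O(1/T)$. This gives \eqref{NM} uniformly on $\cW$, and proves (a).

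For (b), take a cover of $\supp\nu$ by $N(v)$ $v$-boxes. The points $x$ for which $xB_u(\rho)$ meets a given one of them lie in a $u$-box of radius $O(\rho)$. The $\nu$-average of the number of these $v$-boxes meeting $xB_u(\rho)$ is thus $O(N(v)M(u))$. By Markov's inequality and \eqref{light}, most $x$ are suitable centres.

For (c), take the $u$-box supplied by (b) for $v$ and $w$. Its part of the support is covered by $e^{(J(v)+J(w)-2J(u)+o(1))T}$ intersections of a $v$-box with a $w$-box. Two points $x,x'$ of the support in such an intersection satisfy $x'=xg=xg'$, with $g\in B_v(O(\rho))$ and $g'\in B_w(O(\rho))$. By \eqref{inj} at a point of $P(u)$ we have $g=g'$. Each intersection therefore has mass $O(M(v\vee w))$, and comparing masses gives (c).
\end{proof}

We call a tame sequence satisfying \eqref{NM} {\em uniform}. The next lemma says that $J$ is asymptotically linear on small polytopes around almost every point.

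\begin{lemma}\label{lem:h}
For a uniform sequence there are measurable functions $h_{ij}:\Omega\to[0,1]$, $i\neq j$, and a sequence of numbers $\tau\to0$, along which
\begin{equation}\label{lin}
\tau^{-1}J([t]+\tau w)\longrightarrow h(t)\cdot w:=\sum_{i\neq j}h_{ij}(t)w_{ij}
\end{equation}
for almost every $t\in\Omega$, uniformly on bounded sets of shapes. At such a point,
\begin{equation}\label{flow}
\sum_{j\neq i}h_{ij}(t)=\sum_{j\neq i}h_{ji}(t)\qquad\text{for each }i .
\end{equation}
\end{lemma}

\begin{proof}
Call a shape {\em strict} if $w_{ik}<w_{ij}+w_{jk}$ whenever $j\notin\{i,k\}$. The strict shapes form an open convex cone, dense in the cone of all shapes.

Fix $i\neq j$, and let $e_{ij}$ be the matrix unit. Let $\mathcal S$ be the set of strict shapes $v$ with $v_{ij}=0$ and all other off-diagonal entries positive. For $v\in\mathcal S$ with $[t]+v\in\cW$, put
$$
\phi_v(t)=\limsup_{k\to\infty}k\big(J([t]+v+k^{-1}e_{ij})-J([t]+v)\big).
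$$
This lies in $[0,1]$ by Lemma \ref{lem:J}(a). If $v\leq v'$ in $\mathcal S$, then $(v+k^{-1}e_{ij})\vee v'=v'+k^{-1}e_{ij}$, so $\phi_{v'}\leq\phi_v$ by Lemma \ref{lem:J}(c). For any $v,v'\in\mathcal S$ we have $\tau v\leq v'$ when $\tau$ is small. Hence the monotone limit
$$
h_{ij}(t)=\lim_{\tau\downarrow0}\phi_{\tau v}(t)
$$
exists and does not depend on $v$. By dominated convergence and continuity of translations, for every $p\in\fa$ we have
\begin{equation}\label{L1}
\phi_{\tau v}(\,\cdot+\tau p)\to h_{ij}\quad\text{in }L^1_{\rm loc}(\Omega).
\end{equation}

Every strict $w$ can be written as $[p]+v$ with $v\in\mathcal S$. Indeed, for small $c>0$ the matrix $w-c(\one-e_{ij})$ is a shape, and we take $p$ in its polytope with $p_j-p_i=w_{ij}$. Suppose now that $w+re_{ij}=[p_r]+v_r$ is strict for $0\leq r\leq r_0$. As $J$ is Lipschitz,
$$
\tau^{-1}\big(J([t]+\tau(w+r_0e_{ij}))-J([t]+\tau w)\big)=\int_0^{r_0}\phi_{\tau v_r}(t+\tau p_r)\,dr .
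$$
By \eqref{L1}, this tends to $r_0h_{ij}$ in $L^1_{\rm loc}$.

A strict shape $w$ can be joined to $cw$, within the open cone, by finitely many segments parallel to the coordinate axes. Also $\tau^{-1}J([t]+\tau cw)=O(c)$. Letting $c\to0$, we obtain \eqref{lin} in $L^1_{\rm loc}$ for each strict $w$. Along a suitable sequence of $\tau$ the convergence holds almost everywhere for a countable dense set of $w$, and it is then locally uniform in $w$ by the Lipschitz property. Finally, $w=[p]$ gives $h(t)\cdot[p]=0$ for all $p\in\fa$, which is \eqref{flow}.
\end{proof}

We call $t$ a {\em good point} if \eqref{lin} holds there.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The proof rests on three propositions. In each of them $d\geq3$, the sequence $\nu$ is uniform, $t$ is a good point, and $h_{ij}=h_{ij}(t)$.

\begin{proposition}\label{p1}
If $i,j,k$ are distinct and $h_{ij},h_{jk}>0$, then $h_{ik}\geq\min(1,h_{ij}+h_{jk})$.
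\end{proposition}

\begin{proposition}\label{p2}
Let $d$ be prime. Suppose that $\{1,\dots,d\}$ is partitioned into at least two nonempty blocks, and that $h_{ij}=0$ whenever $i$ and $j$ lie in different blocks. Then all $h_{ij}$ vanish.
\end{proposition}

\begin{proposition}\label{p3}
Let $f\in C_c(X)$, and let $\sigma=\sigma_n$ be weights on $\Omega$. Suppose that the functions
$$
\psi_x(s)=\sigma(s)\big(f(xa(Ts))-\mu(f)\big)
$$
converge weak-$*$ in $L^\infty(\Omega)$ to $\psi$, uniformly for $x\in\supp\nu$. If $t$ is a Lebesgue point of $\psi$ and all $h_{ij}$ equal $1$, then $\psi(t)=0$.
\end{proposition}

The first two propositions give a dichotomy for prime $d$:
\begin{equation}\label{dich}
\text{at a good point, either all }h_{ij}=0\ \text{ or all }h_{ij}=1 .
\end{equation}
To see this, draw an arrow from $i$ to $j$ when $h_{ij}>0$. By \eqref{flow}, each arrow lies on a directed cycle. By Proposition \ref{p1}, the relation ``$i=j$ or $h_{ij}>0$'' is transitive, and it is therefore an equivalence relation. If it has several classes, Proposition \ref{p2} applies. Otherwise the least exponent $h_{\min}$ is positive and satisfies $h_{\min}\geq\min(1,2h_{\min})$, so it equals $1$.

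We next show that every finite set of exceptional lattices concentrates on some interval. Let $Y(t,I)$ be the set of $x\in X$ such that $xa(Tt)$ contains a vector $\vecv$ with $0<\|\vecv\|\leq2$ and $\Nm(\vecv)\in I$.

\begin{lemma}\label{lem:conc}
Let $d\geq3$ be prime, $f\in C_c(X)$, $\epsilon>0$ and $0<\kappa\leq1$. There are $\delta>0$ and $T_0$ with the following property. Let $T\geq T_0$, let $\sigma$ be a weight, and let $S$ be a finite nonempty set of lattices with $|E_T(x;f,\sigma)|>\epsilon$. Then there are $t\in\Omega_\delta$ and an interval $I$ of length at least $e^{-T}$ such that
$$
\#(S\cap Y(t,I))\geq e^{\delta T}|I|^\kappa\,\#S .
$$
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $\delta\to0$ and $T\to\infty$. Their normalized counting measures $\nu$ satisfy, for each fixed $t\in\Omega$,
\begin{equation}\label{nonconc}
\nu(Y(t,I))\leq e^{o(T)}|I|^\kappa\qquad\text{whenever }|I|\geq e^{-T}.
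\end{equation}
This property passes to refinements.

For fixed $0<\eta<1$, the interval $I=[-e^{-\eta T},e^{-\eta T}]$ shows that $\ell(xa(Tt))\geq e^{-\eta T}$ outside a set of mass $o(1)$. Use this on a finite $\eta$-net of $\Omega$, and let $\eta\to0$ slowly. We obtain a tame refinement.

Closed balls of $L^\infty(\Omega)$ are compact and metrizable in the weak-$*$ topology. Partition one containing all $\psi_x$ into at most $T$ sets of diameter $o(1)$, and keep the heaviest. After a further refinement, $\psi_x\to\psi$ uniformly on the support. Since $|\int_\Omega\psi|\geq\epsilon|\Omega|$, the function $\psi$ is nonzero on a set of positive measure. By Lemma \ref{lem:J} we may also assume that the sequence is uniform.

Choose a good Lebesgue point $t$ with $\psi(t)\neq0$. By \eqref{dich} and Proposition \ref{p3}, all $h_{ij}(t)$ vanish. So there is $0<\tau<1$ with $J([t]+\tau\one)\leq\kappa\tau/2$, and some $([t]+\tau\one)$-box has mass at least $e^{-(\kappa\tau/2+o(1))T}$. At time $Tt$, the lattices in this box have the form $yg$ with $y$ fixed and $g\in B_{\tau\one}(\rho)$. Each such $g$ differs by $O(e^{-\tau T})$ from a diagonal matrix of determinant one. Choose $\vecv\in y$ with $0<\|\vecv\|\leq1$. Then $\|\vecv g\|\leq2$ and
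$$
\Nm(\vecv g)=\Nm(\vecv)+O(e^{-\tau T}).
$$
The box thus lies in $Y(t,I)$ for an interval of length $\asymp e^{-\tau T}$, contrary to \eqref{nonconc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $|f|\leq1$. Choose $\chi\in C_c(X)$ with $0\leq\chi\leq1$ and $\mu(\chi)>1-\epsilon/8$. Then
$$
|E_T(x;f,\sigma)|\leq|E_T(x;f\chi,\sigma)|+|E_T(x;\chi,1)|+\epsilon/4 ,
$$
so it suffices to treat $f\in C_c(X)$.

Fix $t_0\in\Omega$. The lattices with $\ell(xa(Tt_0))<e^{-T}$ are accounted for by the interval $[-e^{-T},e^{-T}]$. Among the other lattices with $|E_T(x;f,\sigma)|>\epsilon$ we can choose a set $S$ of $e^{O(T)}$ points such that each of them is $x'g$, with $x'\in S$ and
$$
\|a(-Tt)ga(Tt)-1\|\leq e^{-2T}\qquad(t\in\Omega).
$$
Apply Lemma \ref{lem:conc} to $S$, remove $S\cap Y(t,I)$, and repeat until nothing is left. A step with interval $I$ removes a proportion at least $e^{\delta T}|I|^\kappa$ of the remaining points. The intervals used therefore satisfy
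$$
\sum_I e^{\delta T}|I|^\kappa\leq1+\log\#S\ll T .
$$
If $x'\in Y(t,I)$ and $g$ is as above, then $x'ga(Tt)$ contains a nonzero vector of length at most $3$ whose value of $\Nm$ lies within $e^{-T}$ of $I$. Tripling the intervals and decreasing $\delta$ completes the proof.
\end{proof}

In the proofs of the three propositions we use a common normalization. Replacing $x$ by $xa(Tt)$ and $\Omega$ by $\Omega-t$, we assume $t=0$. Given $\eta>0$ and a bounded set of shapes, we fix a sufficiently small $\tau$ from the sequence in Lemma \ref{lem:h}, and then let $n\to\infty$. Put
$$
R=e^{\tau T},\qquad B^w=B_{\tau w}(O(\rho)),
$$
and call a $\tau w$-box a {\em box of type $w$}. Thus $\rho=R^{-o(1)}$, and $g\in B^w$ means $(g-1)_{ij}\ll\rho R^{-w_{ij}}$. For all $w$ in the given set,
\begin{equation}\label{loc}
|J(\tau w)-\tau h\cdot w|\leq\eta\tau,\qquad N(\tau w)\leq R^{h\cdot w+2\eta},\qquad M(\tau w)\leq R^{-h\cdot w+2\eta}.
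\end{equation}

\section{Proof of Proposition \ref{p1}}\label{sec:p1}

In this section $\delta$ denotes a small dyadic scale. A nonempty family of dyadic $\delta$-squares is a {\em $(\delta,s,C)$-set} if every disc of radius $r\in[\delta,1]$ meets at most a proportion $Cr^s$ of them. A {\em dyadic $\delta$-tube} is the union of the lines whose slope and intercept range over a dyadic $\delta$-square, with slopes in $[-1,1]$. A family of tubes is a $(\delta,s,C)$-set if the corresponding family of squares is one.

\begin{theorem}[Ren and Wang {\cite[Theorem 4.1]{RW}}]\label{RW}
Let $0<s\leq1$, $0<s'\leq2$ and $\epsilon>0$. There is $\eta_0>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,s',\delta^{-\eta_0})$-set of squares in $[0,1)^2$. For each $p\in\mathcal P$ let $\mathcal T(p)$ be a $(\delta,s,\delta^{-\eta_0})$-set of tubes meeting $p$, with $\#\mathcal T(p)\asymp L$. Then
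$$
\#\bigcup_{p\in\mathcal P}\mathcal T(p)\gg\delta^{-\min(s',\,(s+s')/2,\,1)+\epsilon}L .
$$
\end{theorem}

Note that necessarily $L\gg\delta^{-s+\eta_0}$, and that we may take $\eta_0\leq\epsilon$.

Relabel the indices so that $(i,j,k)=(1,2,3)$, and put $s=h_{12}$, $s'=h_{23}+h_{13}$. For $z\in[0,1]^3$ with $z_3\leq z_1+z_2$, define a shape $w(z)$ by
$$
w_{12}=z_1,\qquad w_{23}=z_2,\qquad w_{13}=z_3,
$$
with all other off-diagonal entries equal to $1$. Let $u=w(0,0,0)$, and take $\delta\asymp R^{-1}$. Choose a box of type $u$ as in Lemma \ref{lem:J}(b), for the finer types $w(0,1,1)$ and $w(1,0,1)$. Let $x$ be its centre and $\nu'$ the normalized restriction of $\nu$ to it.

Each point of this box is $xg$ for a unique $g\in B^u$. Give it the coordinates
$$
\alpha=g_{12}/g_{22},\qquad\beta=g_{23}/g_{33},\qquad\gamma=g_{13}/g_{33}.
$$
With $n(\alpha,\beta,\gamma)=1+\alpha e_{12}+\beta e_{23}+\gamma e_{13}$, we have $g=n(\alpha,\beta,\gamma)\diag(g_{11},\dots,g_{dd})+O(\rho\delta)$. Moreover
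\begin{equation}\label{heis}
n(\alpha,\beta,\gamma)^{-1}n(\alpha',\beta',\gamma')=n\big(\alpha'-\alpha,\ \beta'-\beta,\ \gamma'-\gamma-\alpha(\beta'-\beta)\big).
\end{equation}
If two points of $\supp\nu'$ lie in a common box of type $w(z)$, then $g^{-1}g'\in B^{w(z)}$ by \eqref{inj}. The three entries on the right of \eqref{heis} are then $O(\delta^{z_1})$, $O(\delta^{z_2})$ and $O(\delta^{z_3})$. Conversely, these three bounds imply $g^{-1}g'\in B^{w(z')}$ for an admissible $z'=z+o(1)$, because $g^{-1}g'\in B^u$ and $\rho=R^{-o(1)}$.

Associate with $xg$ the point $(\beta,\gamma)$ of the plane and the line through it of slope $\alpha$, which has intercept $\gamma-\alpha\beta$. By \eqref{heis}, a box of type $w(0,1,1)$ determines the point up to $O(\delta)$, and a box of type $w(1,0,1)$ determines the line up to $O(\delta)$. Our choice of box and \eqref{loc} therefore give the following on $\supp\nu'$.
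\begin{enumerate}[(i)]
\item The points lie in at most $\delta^{-s'-O(\eta)}$ dyadic $\delta$-squares.
\item The lines belong to at most $\delta^{-s-h_{13}-O(\eta)}$ dyadic $\delta$-tubes.
\end{enumerate}
For $r=\delta^{b}$ with $0\leq b\leq1$, the mass bounds for the types $w(0,b,b)$ and $w(b,1,1)$ give two more facts.
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item The point lies in a given disc of radius $r$ with $\nu'$-probability at most $\delta^{-O(\eta)}r^{s'}$.
\item The point lies in a given $\delta$-square, and the slope in a given interval of length $r$, with $\nu'$-probability at most $\delta^{s'-O(\eta)}r^s$.
\end{enumerate}
These statements are unaffected by a translation of the plane that moves the points into $[0,1)^2$.

Let $\mathcal P$ consist of the squares of probability at least $\delta^{s'+C\eta}$, where $C$ is a large constant. By (i), they carry at least half the mass. By (iii), there are at least $\delta^{-s'+O(\eta)}$ of them, and at most $\delta^{-O(\eta)}(r/\delta)^{s'}$ meet a disc of radius $r$. So $\mathcal P$ is a $(\delta,s',\delta^{-O(\eta)})$-set.

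Condition on a square $p\in\mathcal P$. By (iv), the resulting distribution of tubes gives mass at most $\delta^{-O(\eta)}r^s$ to each disc of radius $r$ in the space of lines. By dyadic pigeonholing there is a family $\mathcal T(p)$ of tubes of comparable masses, with total mass $\gg1/\log(1/\delta)$. It is a $(\delta,s,\delta^{-O(\eta)})$-set. After shrinking $\mathcal P$ by a logarithmic factor, all $\mathcal T(p)$ have comparable size.

Given $\epsilon>0$, Theorem \ref{RW} now applies if $\eta$ is small enough. Compare its conclusion with (ii), and let $\eta$ and $\epsilon$ tend to zero. This gives
$$
h_{13}\geq\min\big(h_{23}+h_{13},\ \tfrac12(h_{12}+h_{23}+h_{13}),\ 1\big).
$$
The first term exceeds $h_{13}$, since $h_{23}>0$. Hence $h_{13}\geq h_{12}+h_{23}$ or $h_{13}=1$. \qed

\section{Proof of Proposition \ref{p2}}\label{sec:p2}

Call a matrix entry {\em transverse} if its row and column lie in different blocks. A lattice whose orbit avoids the cusp has few automorphisms with very small transverse entries. This is the only point at which we need $d$ to be prime.

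\begin{lemma}\label{lem:close}
Let $d\geq3$ be prime. There is $K=K(d)\geq1$ such that the following holds for large $R$ and every partition into at least two blocks. Let $y\in X$ satisfy
\begin{equation}\label{height}
\ell(ya(t))\geq R^{-1}\qquad\text{for }\|t\|\leq K\log R .
\end{equation}
Then the number of $\gamma\in G$ with $y\gamma=y$, with entries at most $R^2$ and with transverse entries at most $R^{2-K}$ in absolute value, is $O((\log R)^{d-1})$.
\end{lemma}

\begin{proof}
In this proof, exponents $O(1)$ depend on $d$ but not on $K$. By \eqref{height}, $y$ has a basis matrix which, together with its inverse, has norm $R^{O(1)}$. Call an endomorphism of the lattice $y$ {\em controlled} if its entries are at most $R^{O(1)}$ and its transverse entries at most $R^{O(1)-K}$. Products of boundedly many controlled endomorphisms are controlled, and so are their integer combinations with coefficients at most $R^{O(1)}$.

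We claim that, for large $K$, a controlled endomorphism $A$ cannot have rank $k$ with $0<k<d$. If it does, $\bigwedge^kA$ has rank one. In a lattice basis it is an integer column times an integer row. In standard coordinates, indexed by $k$-element sets $U,V$, its entries are therefore $\xi_U\omega_V$, where $\omega$ is a nonzero decomposable element of $\bigwedge^ky$ and
$$
R^{-O(1)}\leq\|\xi\|,\|\omega\|\leq R^{O(1)}.
$$
Fix $U$ with $|\xi_U|=\|\xi\|$, and fix a block $S$, of size $m$ say. If $\#(V\cap S)\neq\#(U\cap S)$, every term of the $(U,V)$ minor of $A$ contains a transverse entry. Hence $|\omega_V|\leq R^{O(1)-K}$ for such $V$.

Since $d$ is prime and $0<k,m<d$, the number $\#(U\cap S)-km/d$ has absolute value at least $1/d$. Define $p\in\fa$ by $p_i=\pm(1_S(i)-m/d)$, with the sign chosen so that $\sum_{i\in U}p_i\leq-1/d$. Apply $a(t)$ with $t=\frac K{2d}(\log R)p$. The coordinates $\omega_V$ with $\#(V\cap S)=\#(U\cap S)$ are multiplied by at most $R^{-K/2d^2}$, and the others by at most $R^{K/2}$. Thus
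$$
\|\omega a(t)\|\leq R^{O(1)-K/2d^2}.
$$
Minkowski's theorem gives $\ell(ya(t))^k\ll\|\omega a(t)\|$. For large $K$ this contradicts \eqref{height}, and the claim follows.

Let $\gamma$ be a non-scalar matrix among those to be counted, and let $P$ be a monic irreducible factor over $\Q$ of its characteristic polynomial. Then $P(\gamma)$ is controlled and singular, so it vanishes. Hence $y\otimes\Q$ is a vector space over the field $\Q[\gamma]\neq\Q$. As $d$ is prime, this field has degree $d$, and it is its own centralizer in $\operatorname{End}(y\otimes\Q)$.

Suppose that another of our matrices, $\gamma'$, does not commute with $\gamma$. The algebra generated by $\gamma$ and $\gamma'$ acts irreducibly on $y\otimes\Q$. Its centralizer is a proper subfield of $\Q[\gamma]$, and so equals $\Q$. By the density theorem, the algebra is all of $\operatorname{End}(y\otimes\Q)$. It is spanned by words of length at most $d^2$. By Cramer's rule, a nonzero multiple of a matrix unit in our lattice basis is an integer combination of these words, with coefficients at most $R^{O(1)}$. This contradicts the claim.

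All our matrices are therefore units of a single number field of degree at most $d$, with all conjugates $O(R^2)$. Their logarithmic embeddings lie in a ball of radius $O(\log R)$ in a space of dimension at most $d-1$. Each ball of radius one accounts for $O_d(1)$ units, because their ratios are algebraic integers of bounded degree with bounded conjugates. The lemma follows.
\end{proof}

Suppose now that Proposition \ref{p2} fails, say $h_{12}>0$. Then $1$ and $2$ lie in the same block. Take $K$ from Lemma \ref{lem:close} and $\eta=h_{12}/10$. We use three shapes. Let $w$ have entries $0$ within blocks and $K$ between blocks, so that $h\cdot w=0$. Let
$$
u=(K+1)(\one-e_{12})+[(\tfrac12,-\tfrac12,0,\dots,0)],\qquad v=u+e_{12}.
$$
Then $u_{12}=-1$, $v_{12}=0$, and all other off-diagonal entries of $u$ are at least $K$. Note that $v\leq u\vee w$.

By \eqref{loc}, some intersection $Z$ of a box of type $u$ with a box of type $w$ has mass at least $R^{-h\cdot u-4\eta}$. Fix $y\in Z\cap\supp\nu$. Each $z\in Z\cap\supp\nu$ can be written as
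$$
z=yg_z=yb_z,\qquad g_z\in B^u,\quad b_z\in B^w .
$$
The matrix $\gamma_z=g_zb_z^{-1}$ stabilizes $y$. Its entries are $O(R)$, and its transverse entries are $O(R^{1-K})$. If $\gamma_z=\gamma_{z'}$, then
$$
g_z^{-1}g_{z'}=b_z^{-1}b_{z'}\in B^u\cap B^w\subset B^v .
$$
Each fibre of $z\mapsto\gamma_z$ thus has mass $O(R^{-h\cdot u-h_{12}+2\eta})$. There are consequently $\gg R^{h_{12}-6\eta}=R^{4\eta}$ distinct matrices $\gamma_z$. On the other hand, tameness gives \eqref{height} once $\tau$ is small and $n$ is large. This contradicts Lemma \ref{lem:close}. \qed

\section{Proof of Proposition \ref{p3}}\label{sec:p3}

We need an exponential large deviation bound for $\mu$ that is uniform in the weight. Bounds of this type are well known. The proof below combines shadowing with Gillman's argument for expander walks \cite{Gil}.

\begin{lemma}\label{lem:ld}
Let $d\geq3$, $f\in C_c(X)$, $\epsilon>0$ and $P=P(\one)$. There is $c>0$ such that, for all large $S$ and all weights $\sigma$ on $P$,
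$$
\mu\bigg\{x:\ \bigg|\frac1{|P|}\int_P\sigma(t)\big(f(xa(St))-\mu(f)\big)\,dt\bigg|>\epsilon\bigg\}\leq e^{-cS}.
$$
\end{lemma}

\begin{proof}
Put $f_0=f-\mu(f)$, and assume $|f_0|\leq1$. Let $G$ act diagonally on $Y=X\times X$, with measure $dy=d\mu\,d\mu$. Put
$$
F=f_0\otimes f_0,\qquad F_S(y)=\frac1{|P|}\int_PF(ya(St))\,dt,\qquad\xi=\epsilon^2/2 .
$$
Replacing $\sigma$ by $-\sigma$ if necessary, we need only bound the measure of the set $Z$ where the weighted average exceeds $\epsilon$. By the Cauchy--Schwarz inequality in $t$, the mean of $F_S$ over $Z\times Z$ is at least $2\xi$. So $\{F_S>\xi\}$ has measure at least $\xi\mu(Z)^2$, and it suffices to show that this set is exponentially small.

Choose a neighbourhood $\mathcal O$ of the identity such that $|F(yg)-F(y)|\leq\xi/4$ for all $y\in Y$ and $g\in\mathcal O$. Fix $b=a(t_0)$, where $t_0$ has distinct coordinates. There is a bounded open neighbourhood $\mathcal U$ of the identity with the following shadowing property: for every sequence $(g_j)_{j\in\Z}$ in $\mathcal U$ there are $o_j\in\mathcal O$ and $z_j\in\fa$, with $\|z_j\|\leq1$, such that
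\begin{equation}\label{shadow}
o_{j-1}\,b\,g_j=b\,a(z_j)\,o_j .
\end{equation}
To see this, write $o_j=\exp W_j$ with $W_j$ off-diagonal, and regard \eqref{shadow} as defining $(\log g_j)$ in terms of the bounded sequence $(W_j,z_j)$. The derivative at zero is
$$
(W_j,z_j)\longmapsto(W_j-b^{-1}W_{j-1}b+\diag z_j).
$$
It is invertible on bounded sequences, since conjugation by $b$ has no eigenvalue of modulus one on the off-diagonal matrices. The inverse function theorem gives the property.

Let $Q\varphi(y)$ be the average of $\varphi(ybg)$ over $g\in\mathcal U$. The group $G$ has property (T), and it acts ergodically on $Y$ by the Howe--Moore theorem. Hence $Q$ has norm $\vartheta<1$ on the functions of mean zero in $L^2(Y)$. Let $\varphi$ be a unit vector with mean-zero part $\varphi_0$. As $F$ has mean zero, for small $\theta>0$ we get
$$
\|Q(e^{\theta F}\varphi)\|^2\leq1-(1-\vartheta^2)\|\varphi_0\|^2+O(\theta\|\varphi_0\|+\theta^2)\leq1+O(\theta^2).
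$$
Iterating $k$ times, we see that the mean of $\exp(\theta\sum_{j=1}^kF(ybg_1\cdots bg_j))$ over $y\in Y$ and $g_j\in\mathcal U$ is at most $e^{C\theta^2k}$. Fix $g_1,\dots,g_k$ for which the mean over $y$ satisfies this bound. By \eqref{shadow}, $o_0bg_1\cdots bg_j=a(s_j)o_j$ with $s_j=O(k)$. Substituting $yo_0$ for $y$ yields
\begin{equation}\label{expm}
\int_Y\exp\Big(\theta\sum_{j=1}^kF(ya(s_j))\Big)\,dy\leq\exp(C\theta^2k+\theta\xi k/4).
\end{equation}

Take $k=\lfloor c_1S\rfloor$, with $c_1>0$ so small that $|F_S(ya(s_j))-F_S(y)|\leq\xi/4$ for all $y$ and $j$. By Jensen's inequality in $t$ and the invariance of $dy$, \eqref{expm} remains true with $F_S$ in place of $F$. Therefore
$$
\int_Ye^{\theta kF_S(y)}\,dy\leq\exp(C\theta^2k+\theta\xi k/2).
$$
With $\theta$ small and fixed, Markov's inequality bounds the measure of $\{F_S>\xi\}$ by $e^{-\theta\xi k/4}$.
\end{proof}

Suppose that $\psi(0)\neq0$, and put $\epsilon=|\psi(0)|/4$. Take $c$ from Lemma \ref{lem:ld}, and let $\eta=c/2$. For small $\tau$, the average of $\psi$ over $\tau P$ exceeds $3\epsilon$ in absolute value. For large $n$, the average of $\psi_x$ then exceeds $2\epsilon$ in absolute value for all $x\in\supp\nu$.

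Since $f$ is uniformly continuous and $\rho\to0$, every box of type $\one$ centred in $\supp\nu$ lies in the set of Lemma \ref{lem:ld}, with $S=\tau T$ and the weight $t\mapsto\sigma(\tau t)$. That set has measure at most $R^{-c}$. By \eqref{vol} and \eqref{inj}, each box has measure $R^{-d(d-1)-o(1)}$. A maximal disjoint family of them therefore gives
$$
N(\tau\one)\leq R^{d(d-1)-c+o(1)},\qquad\text{that is,}\qquad J(\tau\one)\leq\tau\big(d(d-1)-c\big).
$$
This contradicts \eqref{loc}, since $h\cdot\one=d(d-1)$. \qed

\end{document}
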